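\documentclass[12pt,reqno]{amsproc}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\BH}{\mathcal B(\mathcal H)}
\newcommand{\LL}{\mathsf L}
\newcommand{\mm}{\mathsf m}
\newcommand{\tm}{\widetilde{\mathsf m}}
\newcommand{\pp}{\mathsf p}
\begin{document}

\title[A criterion for diagonalization]{A criterion for diagonalization modulo norm ideals in semifinite von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1<r<\infty$, we determine which commuting self-adjoint tuples in a countably decomposable semifinite von Neumann algebra are arbitrarily small $\max\{\|\cdot\|,\|\cdot\|_r\}$-perturbations of commuting diagonal tuples. The criterion is sufficient for every fully symmetric norm. In type I algebras it is also necessary for every such norm. In particular, a normal operator on a separable Hilbert space is diagonal plus trace class if and only if its spectral measure is concentrated on a set of zero length.
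\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal H$ be a separable Hilbert space. For one self-adjoint operator on $\mathcal H$, it has long been known which perturbations can make it diagonal. In 1958, extending theorems of Weyl and von Neumann, Kuroda \cite{Kuroda} showed that any norm ideal other than the trace class will do. For the trace class the answer depends on the operator. By the work of Kato \cite{Kato}, Rosenblum \cite{Ros}, and Carey and Pincus \cite{CP}, diagonalization is possible exactly when the spectral measure is singular.

In 1979, Voiculescu \cite{Voi} diagonalized $n\ge2$ commuting self-adjoint operators modulo the Schatten $n$-class. Bercovici and Voiculescu \cite{BV} replaced this class by any ideal not contained in the Lorentz $(n,1)$ ideal. For smaller ideals the spectral measure matters again. David and Voiculescu \cite{DV} proved that a measure with $\nu(B(x,t))\le Ct^r$ is an obstruction for the Lorentz $(r,1)$ ideal, provided $r>1$.

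Xia \cite{Xia1,Xia2,Xia3} treated general measures by means of the numbers $\nu(Q)/\ell(Q)$, where $Q$ is a dyadic cube of side $\ell(Q)$. He obtained a sufficient condition for diagonalization modulo an arbitrary ideal, and an obstruction theorem for ideals satisfying a quantitative Kuroda condition (QK). That condition excludes the trace class and the ideals close to it.

The problem was carried over to semifinite factors by Zsid\'o \cite{Zsido} and Kaftal \cite{Kaftal}. Li, Shen and Shi \cite{LSS} proved that $n\ge2$ commuting self-adjoint operators in a countably decomposable, properly infinite semifinite factor can be diagonalized by perturbations small in $\max\{\|\cdot\|,\|\cdot\|_n\}$. They also treated normal operators in semifinite algebras with separable predual.

Ber, Sukochev, Zanin and Zhao \cite{BSZZ1} then reduced diagonalization in any countably decomposable semifinite algebra to the vanishing of the quasicentral modulus. In \cite{BSZZ2} they deduced that every $n$-tuple can be diagonalized modulo a symmetric space $E$ if $E\cap L_\infty\not\subset L_{n,1}$. These theorems give no criterion in terms of the spectral measure when $E\cap L_\infty\subset L_{n,1}$, for instance when $E=L_r$ with $r<n$.

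We give such a criterion. Let $a=(a_1,\dots,a_n)$ be a commuting self-adjoint tuple in $\M$ with joint spectral measure $e$. For a projection $p$ of finite trace, let $\theta_p$ be the singular value function of
\[
\bigoplus_Q\ \frac{p\,e(Q)\,p}{\ell(Q)},
\]
where $Q$ runs over the dyadic cubes in $\R^n$ of side at most $1$. Write $E^\times$ for the K\"othe dual of $E$. We say that $E$ satisfies (QK) if, for some $\beta<1$ and $C>0$, we have $\|g(\cdot/s)\|_E\le Cs^\beta\|g\|_E$ for all $s\ge1$ and $g\in E$.

\vspace{0.2cm}

\textsc{Theorem} \ref{main}. \emph{Let $\M$ be a countably decomposable von Neumann algebra with a faithful normal semifinite trace $\tau$, and let $E$ be a fully symmetric space on $(0,\infty)$. Consider the following statements.}
\begin{enumerate}
\item[(i)] \emph{For every $\epsilon>0$ there are commuting diagonal operators $d_1,\dots,d_n$ in $\M$ with $\max_j\{\|a_j-d_j\|,\|a_j-d_j\|_E\}\le\epsilon$.}
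\item[(ii)] \emph{$\theta_p\notin E^\times$ for every nonzero projection $p\in\M$ of finite trace.}
\end{enumerate}
\emph{Then {\rm(ii)} implies {\rm(i)}. The converse holds if {\rm(a)} $E$ satisfies {\rm(QK)}, or {\rm(b)} $\M$ is of type {\rm I}, or {\rm(c)} $n=1$.}

\vspace{0.2cm}

Case (a) includes all the spaces $L_r$ and $L_{r,1}$ with $1<r<\infty$. Case (b) settles the problem in $\BH$ for all norm ideals. For the trace class it gives the following extension of the Kato--Rosenblum and Carey--Pincus characterization.

\vspace{0.2cm}

\textsc{Corollary} \ref{length}. \emph{A commuting self-adjoint tuple in $\BH$ is a trace class perturbation of a commuting diagonal tuple if and only if its spectral measure is concentrated on a set of zero one-dimensional Hausdorff measure.}

\vspace{0.2cm}

For $\M=\BH$, the implication (ii)$\Rightarrow$(i) and case (a) are essentially Xia's results. What is new is their extension to semifinite algebras, and the removal of (QK) in type I. We have not been able to decide (i)$\Rightarrow$(ii) when $\M$ has a type II summand, $n\ge2$, and $E$ fails (QK).

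The key ingredient in case (b) is Theorem \ref{trace}. Its proof uses the conical energy studied by Chang and Tolsa \cite{CT}, stopping scales in the style of David and Semmes \cite{DS}, and almost orthogonality as in David and Journ\'e \cite{DJ}. We combine these with a correction by kernels perpendicular to $x-y$. To pass from the trace class to other ideals we use a recent theorem of Moyart \cite{Moy}; Corollary \ref{length} does not depend on it.

Section 2 fixes notation. Section 3 proves (ii)$\Rightarrow$(i), and Section 4 constructs the obstructions for cases (a) and (c). Section 5 proves the trace class inequality. In Section 6 we treat type I algebras, complete the proof of the main theorem, and draw its consequences.

\section{Preliminaries and Notation}

Throughout, $\M$, $\tau$, $E$, $a$ and $e$ are as above. An operator has \emph{finite rank} if its range projection has finite trace. It is \emph{diagonal} if it equals $\sum_m\lambda_mp_m$ for countably many orthogonal projections $p_m\in\M$. Unless stated otherwise, $C$ is a constant depending only on $n$.

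\subsection{Symmetric norms}

We write $\mu(x)$ for the singular value function of $x$, and $x\prec\!\prec y$ if $\int_0^s\mu(x)\le\int_0^s\mu(y)$ for all $s>0$. Full symmetry of the Banach function space $E$ means that $f\prec\!\prec g\in E$ implies $f\in E$ and $\|f\|_E\le\|g\|_E$. Put
\[
\|x\|_E=\|\mu(x)\|_E,\qquad \|\theta\|_{E^\times}=\sup_{\|g\|_E\le1}\int_0^\infty\mu(\theta)\mu(g).
\]
See \cite{DPS} for background. On finite rank operators, the norm of any symmetrically normed ideal of $\BH$ has the form $\|\cdot\|_E$.

\begin{theorem}[{\cite[Theorem 1.2 and Remark 1.3]{BSZZ1}}]\label{bszz}
Suppose that for every finite rank projection $f$ and every $\epsilon>0$ there is a finite rank operator $A$ with $f\le A\le I$ and $\max_j\|[a_j,A]\|_E\le\epsilon$. Then statement {\rm(i)} holds.
\end{theorem}

\subsection{Dyadic densities}

For $k\ge0$, let $\D_k$ be the family of half-open dyadic cubes of side $2^{-k}$. Write $Q\sim Q'$ if $Q,Q'$ have the same side and their closures meet. Put
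\[
\EE_k(y)=\sum_{Q\in\D_k}e(Q)ye(Q),\qquad \N_k=\EE_k(\M),\qquad \alpha_\xi(y)=e^{i\xi\cdot a}ye^{-i\xi\cdot a}.
\]
The algebras $\N_k$ decrease, and each is invariant under $\alpha_\xi$.

The function $\theta_p$, which may take the value $\infty$, is also the singular value function of $\bigoplus_k2^k\EE_k(p)$. Put $\Theta_p(s)=\int_0^s\theta_p$.

Call $v=(v_k)$ \emph{admissible} if each $v_k\in\N_k$ is positive of finite rank and only finitely many are nonzero. We identify $v$ with $\bigoplus_kv_k$. By Ky Fan's maximum principle, for decreasing $g\ge0$,
\begin{equation}\label{kyfan}
\int_0^\infty\theta_p\,g=\sup\Big\{\sum_k2^k\tau(pv_k): v\text{ admissible},\ v\prec\!\prec g\Big\}.
\end{equation}
For $g=1_{(0,s)}$, the constraint says that $v_k\le I$ and $\sum_k\tau(v_k)\le s$.

An integer translation of $a$ does not change $\theta_p$. Replacing $a$ by $a/2$ doubles the direct sum above and adds one bounded finite rank summand. Neither operation affects (i) or (ii). \emph{We therefore assume that the joint spectrum of $a$ lies in $[0,\frac12)^n$.}

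\begin{lemma}\label{basic}
Let $p$ be a nonzero finite rank projection.
\begin{enumerate}
\item $\Theta_p(2^ns)\ge2\Theta_p(s)$ for all $s>0$.
\item If $\theta_p\in E^\times$, there is a nonzero projection $p'\le p$ such that $\theta_{p'}$ is bounded and belongs to $E^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $w\in\N_k$ is a projection, the range projection $w'$ of $\EE_{k+1}(w)$ lies in $\N_{k+1}$ and satisfies $w\le w'$ and $\tau(w')\le2^n\tau(w)$. Given an admissible $v$ with $v_k\le I$, put $v'_{k+1}=\int_0^1(1_{(t,1]}(v_k))'\,dt$. Then $v_k\le v'_{k+1}\le I$ and $\tau(v'_{k+1})\le2^n\tau(v_k)$. Now use \eqref{kyfan}.

(2) Since $E^\times\subset L_1+L_\infty$, for some $\lambda$ the operator
\[
h=\sum_Q\big(\ell(Q)^{-1}pe(Q)p-\lambda\big)_+
\]
belongs to $L_1(p\M p)$. For large $L$ the projection $p'=p\,1_{[0,L]}(h)$ is nonzero, and $\theta_{p'}\le\min\{\theta_p,\lambda+L\}$.
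\end{proof}

\begin{lemma}\label{band}
Let $h\in L_1(\R^n)$ be real, and suppose that $\int h(\xi)e^{i\xi\cdot x}d\xi$ vanishes for $x\notin[-1,1]^n$. Then for $y\ge0$,
\[
\pm\int h(\xi)\alpha_{2^k\xi}(y)\,d\xi\le3^n\int|h(\xi)|\,\alpha_{2^k\xi}(\EE_ky)\,d\xi.
\]
\end{lemma}

\begin{proof}
On the left we may replace $y$ by $y'=\sum_{Q\sim Q'}e(Q)ye(Q')$, with $Q,Q'\in\D_k$, since the other blocks contribute zero. Summing the inequalities
\[
\pm\big(e(Q)ye(Q')+e(Q')ye(Q)\big)\le e(Q)ye(Q)+e(Q')ye(Q')
\]
gives $\pm y'\le3^n\EE_ky$.
\end{proof}

Fix a real even smooth function $\phi$ supported in $[-1,1]^n$ and equal to $1$ on $[-\frac12,\frac12]^n$. Put $\phi_k(x)=\phi(2^kx)$ and $\psi_j(x)=x_j|x|^{-2}(\phi(x)-\phi(2x))$. Then
\begin{equation}\label{LP}
\phi_k(x)-\phi_{k+1}(x)=2^k\sum_jx_j\psi_j(2^kx).
\end{equation}
There are real Schwartz functions $h_0,\dots,h_n$ with $\phi(x)=\int h_0(\xi)e^{i\xi\cdot x}d\xi$ and $\psi_j(x)=i\int h_j(\xi)e^{i\xi\cdot x}d\xi$.

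\section{Diagonalization in Semifinite von Neumann Algebras}

\subsection{Some lemmas}

We first dominate $\sum_k2^kv_k$ by an operator whose commutators with $a$ are controlled by $v$.

\begin{lemma}\label{majorant}
Let $v=(v_k)_{k\le k_0}$ be an admissible sequence of projections, and put $N=\sum_k\tau(v_k)$. There is $B\ge\sum_k2^kv_k$ in $\M$ such that
\[
\|B\|\le C2^{k_0},\quad\|B\|_1\le C2^{k_0}N,\quad\|[a_j,B]\|\le C,\quad\|[a_j,B]\|_1\le CN.
\]
\end{lemma}

\begin{proof}
The operators $b_{k,j}=2^ka_j-\lfloor2^ka_j\rfloor$ are commuting positive contractions in $\N_k$, and $2^k[y,a_j]=[y,b_{k,j}]$ for $y\in\N_k$. In multi-index notation, define
\[
\tilde v_k=\sum_{\gamma\in\mathbb Z_+^n}4^{-|\gamma|}\,b_k^\gamma v_kb_k^\gamma\in\N_k.
\]
Then $v_k\le\tilde v_k\le C$ and $b_{k,j}\tilde v_kb_{k,j}\le4\tilde v_k$. Expanding $(I\pm ib_{k,j})\tilde v_k(I\mp ib_{k,j})\ge0$ gives $\pm i[\tilde v_k,b_{k,j}]\le5\tilde v_k$. The inequality $\|(\sum y_my_m^*)^{1/2}\|_1\le\sum\|y_m\|_1$ gives $\tau(\tilde v_k^{1/2})\le2^n\tau(v_k)$.

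Put $T=\sum_k4^k\tilde v_k$ and $R=\sum_k2^k\tilde v_k$. Thus $\pm i[T,a_j]\le5R$. For $2^{k-1}\le s\le2^k$, operator monotonicity gives
\[
T(T+s^2)^{-1}\ge\tilde v_k(\tilde v_k+I)^{-1}\ge\tilde v_k/C.
\]
Since $T^{1/2}=\frac2\pi\int_0^\infty T(T+s^2)^{-1}ds$, it follows that $R\le CT^{1/2}$.

For $\epsilon>0$, put $T_\epsilon=T+\epsilon I$ and consider the positive map
\[
\Psi(y)=\frac2\pi\int_0^\infty s^2(T_\epsilon+s^2)^{-1}y(T_\epsilon+s^2)^{-1}ds.
\]
We have $[T_\epsilon^{1/2},a_j]=\Psi([T,a_j])$, so $\pm i[T_\epsilon^{1/2},a_j]\le5\Psi(R)$. Moreover $\Psi(R)\le C\Psi(T_\epsilon^{1/2})=CI/2$. Since $T_\epsilon\ge4^k\tilde v_k+\epsilon I$,
\[
\tau(\Psi(R))=\frac12\sum_k2^k\tau(T_\epsilon^{-1/2}\tilde v_k)\le\frac12\sum_k\tau(\tilde v_k^{1/2})\le CN.
\]
Let $\epsilon\to0$ and take $B=CT^{1/2}$. The bounds on $B$ itself follow from $\|T\|\le C4^{k_0}$ and $\|T^{1/2}\|_1\le\sum_k2^k\tau(\tilde v_k^{1/2})$.
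\end{proof}

\begin{lemma}\label{majorant2}
For every admissible $v$ there is $B\in L_1(\M)\cap\M$ such that $B\ge\sum_k2^kv_k$ and $[a_j,B]\prec\!\prec Cv$ for all $j$.
\end{lemma}

\begin{proof}
For $m\in\mathbb Z$, put $v_{k,m}=1_{(2^m,\infty)}(v_k)$ and $N_m=\sum_k\tau(v_{k,m})$. Then
\[
v_k\le\sum_m2^mv_{k,m},\qquad\sum_m2^m1_{(0,N_m)}\le2\mu(v).
\]
Lemma \ref{majorant}, applied to $(v_{k,m})_k$, gives $B_m$ with $[a_j,B_m]\prec\!\prec C1_{(0,N_m)}$. The series $B=\sum_m2^mB_m$ converges in $L_1(\M)\cap\M$ and has the required properties.
\end{proof}

\subsection{Sufficiency of the criterion}

\begin{theorem}\label{suff}
Statement {\rm(ii)} implies statement {\rm(i)}.
\end{theorem}

\begin{proof}
Put $F=E+L_1$. Then $F^\times\subset E^\times$, $\|\cdot\|_F\le\|\cdot\|_1$, and $F\cap L_\infty=E\cap L_\infty$ with equivalent norms. So it suffices to verify the hypothesis of Theorem \ref{bszz} for $F$.

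Fix a finite rank projection $f$ and $\delta>0$. Let $\mathcal C$ be the convex set of operators $\sum_k2^kv_k-y$, where $v$ is admissible, $\|v\|_F\le\delta$, and $y\ge0$ has finite rank. We claim that $f$ lies in the $L_1$-closure of $\mathcal C$.

Otherwise, the Hahn--Banach theorem gives a self-adjoint $\rho\in\M$ with $\sup_{z\in\mathcal C}\tau(\rho z)<\tau(\rho f)$. Necessarily $\rho\ge0$ and $\rho\ne0$. Choose a nonzero finite rank projection $p$ dominated by a multiple of $\rho$. Then $\sum_k2^k\tau(pv_k)$ is bounded over all admissible $v$ with $\|v\|_F\le\delta$. By \eqref{kyfan}, $\theta_p\in F^\times$, contrary to (ii).

By the claim and Lemma \ref{majorant2}, there are positive $B,h\in L_1(\M)\cap\M$ with
\[
f\le B+h,\qquad\|h\|_1\le\delta,\qquad\|[a_j,B]\|_F\le C\delta.
\]
Put $L=\delta^{-1/2}$ and $A=I-(I+LB)^{-1}$. Then $\|[a_j,A]\|_F\le CL\delta$. The resolvent identity and the inequality $(I+LB+Lh)^{-1}\le(I+Lf)^{-1}$ give
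\[
\tau(f(I-A))\le\tau(f)/L+L\delta.
\]
The operator $A'=f+(I-f)A(I-f)$ belongs to $L_1(\M)$, satisfies $f\le A'\le I$, and
\[
\|A'-A\|_1\le2\|(I-A)f\|_1\le2\,\tau(f)^{1/2}\,\tau(f(I-A))^{1/2}.
\]
Hence $\|[a_j,A']\|_F\to0$ as $\delta\to0$. Finally, $A'1_{(\eta,1]}(A')$ has finite rank, dominates $f$, and tends to $A'$ in $L_1$ as $\eta\to0$.
\end{proof}

\section{Obstructions in Semifinite von Neumann Algebras}

In this section $p$ is a nonzero finite rank projection with $\theta_p$ bounded, and $A$ is self-adjoint of finite rank.

\subsection{Spaces satisfying (QK)}

With $h_1,\dots,h_n$ as in Section 2, put
\[
\mathcal A_k(y)=\int\sum_{j=1}^n|h_j(\xi)|\,\alpha_{2^k\xi}(y)\,d\xi.
\]
The next lemma is an operator version of Wolff's inequality \cite{HW}.

\begin{lemma}\label{wolff}
If $w$ is a projection of finite trace $s$ and $0<\epsilon<1$, then
\[
\sum_k2^k\tau(p\,\mathcal A_k\EE_kw)\le C_\epsilon\sum_{m\ge1}2^{-(1-\epsilon)m}\,\Theta_p(2^ms),
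\]
where $C_\epsilon$ depends only on $n$ and $\epsilon$.
\end{lemma}

\begin{proof}
It suffices to sum over $k\le k_0$, for arbitrary $k_0$. Put $w_k=\EE_kw$. For each $m\ge1$, Cuculescu's theorem \cite{Cuc} for the martingale $w_{k_0},\dots,w_0$ gives projections $q_{k,m}\in\N_k$, increasing in $k$, with
\[
q_{k,m}w_kq_{k,m}\le2^{-m},\qquad\tau(I-q_{0,m})\le2^ms.
\]
Put $f_{k,m}=I-\bigwedge_{l\le m}q_{k,l}$, with $f_{k,0}=0$ and $f_{k_0+1,m}=0$. Then $\tau(f_{0,m})\le2^{m+1}s$.

For fixed $k$, the projections $\pi_m=f_{k,m}-f_{k,m-1}$ satisfy $\pi_mw_k\pi_m\le2^{1-m}\pi_m$, and their sum dominates the support of $w_k$. By the Cauchy--Schwarz inequality,
\[
w_k\le C_\epsilon\sum_m2^{\epsilon m}\pi_mw_k\pi_m\le2C_\epsilon\sum_m2^{-(1-\epsilon)m}f_{k,m}.
\]
For fixed $m$, write $f_{k,m}=\sum_{l\ge k}p_l$, where $p_l=f_{l,m}-f_{l+1,m}\in\N_l$. Then
\[
\sum_k2^k\mathcal A_kf_{k,m}=\sum_l2^lv_l,\qquad v_l=\sum_{k\le l}2^{k-l}\mathcal A_kp_l\in\N_l.
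\]
Here $0\le v_l\le C$ and $\sum_l\tau(v_l)\le C2^ms$. Approximating the $v_l$ by finite rank operators and using \eqref{kyfan}, we get $\sum_l2^l\tau(pv_l)\le C\Theta_p(2^ms)$.
\end{proof}

\begin{proposition}\label{QK}
If $E$ satisfies {\rm(QK)} and $\theta_p\in E^\times$, then
\[
|\tau(pA)|\le C_E\|\theta_p\|_{E^\times}\sum_j\|[a_j,A]\|_E,
\]
where $C_E$ depends only on $n$ and $E$.
\end{proposition}

\begin{proof}
Put $K_j=i[a_j,A]$ and $\Phi_k(y)=\int h_0(\xi)\alpha_{2^k\xi}(y)d\xi$. By our normalization of the spectrum, $\Phi_0(A)=A$. By Lemma \ref{band},
\[
|\tau(p\,\Phi_k(A))|=|\tau(\Phi_k(p)A)|\le C2^{-k}\|\theta_p\|_\infty\|A\|_1\longrightarrow0.
\]
By \eqref{LP},
\[
\Phi_k(A)-\Phi_{k+1}(A)=2^k\sum_j\int h_j(\xi)\alpha_{2^k\xi}(K_j)\,d\xi.
\]
Applying Lemma \ref{band} to the positive and negative parts of $K_j$, we obtain
\[
|\tau(pA)|\le3^n\sum_j\sum_k2^k\tau(p\,\mathcal A_k\EE_k|K_j|).
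\]
Write $|K_j|=\int_0^\infty1_{(t,\infty)}(|K_j|)\,dt$ and apply Lemma \ref{wolff} with $\epsilon<1-\beta$. The right side is at most a constant times
\[
\sum_j\sum_m2^{-(1-\epsilon)m}\int_0^\infty\theta_p(u)\,\mu(K_j)(2^{-m}u)\,du.
\]
By (QK), each integral is at most a constant times $2^{\beta m}\|\theta_p\|_{E^\times}\|K_j\|_E$, so the series converges.
\end{proof}

\subsection{One self-adjoint operator}

The following is the usual smoothness argument of scattering theory; compare \cite{LSSW}.

\begin{proposition}\label{one}
If $n=1$, then $|\tau(pA)|\le C\int_0^\infty\theta_p\,\mu([a,A])$.
\end{proposition}

\begin{proof}
The concave function $\Theta_p$ satisfies $\Theta_p(2s)\ge2\Theta_p(s)$, so $\theta_p$ is a constant $c$. For $R=2^k$, Lemma \ref{band} with the Fej\'er kernel gives $\int_0^R\alpha_{-\xi}(p)d\xi\le Cc$. Since
\[
A=\frac1R\int_0^R\alpha_\xi(A)\,d\xi-\int_0^R\Big(1-\frac\xi R\Big)\alpha_\xi(i[a,A])\,d\xi,
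\]
we get $|\tau(pA)|\le Cc\,(\|A\|_1/R+\|[a,A]\|_1)$. Let $k\to\infty$.
\end{proof}

\section{Measures of Linear Growth and the Trace Class}

In this section $\nu$ is a nonzero measure on $\R^n$ with compact support $S$, and
\begin{equation}\label{growth}
\nu(B(x,t))\le t\qquad(x\in\R^n,\ t>0).
\end{equation}
Summing over dyadic annuli gives, for $L\ge1$,
\begin{equation}\label{annuli}
\int_{t\le|x-y|\le Lt}\frac{d\nu(y)}{|x-y|}\le2+2\log_2L,\qquad\int\frac{d\nu(y)}{(|x-y|+t)^2}\le\frac Ct.
\end{equation}
We identify a kernel $W$ on $S\times S$ with its integral operator on $L^2(\nu)$, and put $W^\top(x,y)=W(y,x)$. We call $W$ antisymmetric if $W^\top=-W$. For vector or matrix kernels, $\|W\|$ is the largest operator norm of an entry. Here $p$ and $q$ denote integers.

Our aim is to find uniformly bounded operators $Y$, with $\R^n$-valued kernels, such that $(x-y)\cdot Y(x,y)\to1$ off the diagonal. The Riesz kernel satisfies this identity but need not be bounded. Instead we split the scales into ranges, on each of which a kernel adapted to one cone is bounded. We then correct these pieces, without changing their scalar product with $x-y$, so that they annihilate constants and become almost orthogonal.

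\subsection{Cones and stopping scales}

Let $n\ge2$ and $\eta=1/(8n)$. For $1\le j\le n$, choose a smooth even function $c_j$ on $\R^n\setminus\{0\}$, homogeneous of degree $-1$, with $0\le c_j(z)\le1/|z|$ and
\[
c_j(z)=1/|z|\ \text{ if }|z_j|\le\eta|z|,\qquad c_j(z)=0\ \text{ if }|z_j|\ge2\eta|z|.
\]
The index of $c_j$ is read modulo $n$. We temporarily assume that
\begin{equation}\label{infinite}
\int c_j(x-y)\,d\nu(y)=\infty\qquad\text{for all }x\in S\text{ and all }j.
\end{equation}
This assumption is removed in the proof of Theorem \ref{trace}.

Fix a smooth decreasing function $\varphi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Given positive functions $r_i$ on $S$, put
\[
\bar r_i(x,y)=r_i(x)+r_i(y),\qquad\sigma_i(x,y)=\varphi\Big(\frac{|x-y|}{\bar r_i(x,y)}\Big),\qquad\delta_i=\sigma_i-\sigma_{i+1}.
\]

\begin{lemma}\label{stop}
There are a constant $0<\gamma\le\frac1{100}$, depending only on $n$, and $\frac1{100}$-Lipschitz functions $r_i:S\to(0,\infty)$, such that $r_0=\operatorname{diam}S$, $r_{i+1}\le\gamma r_i$, and
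\[
1\le\int\delta_i(x,y)c_i(x-y)\,d\nu(y)\le C\qquad(x\in S,\ i\ge0).
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be large and put $\gamma=2^{1-\Lambda/2}$. The constants in this proof do not depend on $\Lambda$. Given $r_i$, define
\[
J(x,t)=\int_{t\le|x-z|\le r_i(x)}c_i(x-z)\,d\nu(z),\qquad t(x)=\max\{t:J(x,t)\ge\Lambda\}.
\]
By \eqref{infinite} and \eqref{annuli}, $0<t(x)\le\gamma r_i(x)$ and $J(x,t(x))\le\Lambda+C$. Put
\[
r_{i+1}(x)=\sup_{y\in S}\big(t(y)-|x-y|/100\big).
\]
This function is $\frac1{100}$-Lipschitz, and $t(x)\le r_{i+1}(x)\le\gamma r_i(x)$. In particular $J(x,r_{i+1}(x))\le\Lambda+C$.

For a lower bound, choose $y$ with $t(y)-|x-y|/100\ge r_{i+1}(x)/2$. Then $|x-y|\le100t(y)$ and $r_{i+1}(x)\le2t(y)$. If $200t(y)\le|y-z|\le r_i(y)/4$, then $r_{i+1}(x)\le|x-z|\le r_i(x)$ and
\[
|c_i(x-z)-c_i(y-z)|\le Ct(y)|y-z|^{-2}.
\]
The remaining $z$ contribute at most $C$ to $J(y,t(y))$. By \eqref{annuli}, $J(x,r_{i+1}(x))\ge\Lambda-C$.

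Finally, $0\le\delta_i\le1$. This kernel equals $1$ if $5r_{i+1}(x)\le|x-y|\le r_i(x)$, and vanishes unless $r_{i+1}(x)\le|x-y|\le5r_i(x)$. So the integral in the statement differs from $\Lambda$ by at most $C$. Fix $\Lambda$ large enough.
\end{proof}

Define the symmetric kernels
\[
\pp_i=\frac{\bar r_i}{(|x-y|+\bar r_i)^2},\qquad\mm_i=\delta_i\,c_i(x-y)+\pp_i+\pp_{i+1},\qquad\tm_l=\sum_{i=l}^{l+n-1}\mm_i.
\]
\emph{Their operator norms are at most $C$.} For $\delta_ic_i$ this is Schur's test. The kernel $\pp_i$ is at most $r_i(x)(|x-y|+r_i(x))^{-2}$ plus its transpose. That operator is dominated by $C\sup_tt^{-1}\int_{B(x,t)}|f|d\nu$. By \eqref{growth} and the Vitali covering lemma, this maximal function is bounded on $L^\infty(\nu)$ and of weak type $(1,1)$, hence bounded on $L^2(\nu)$.

Let $g$ be one of the finitely many smooth functions, homogeneous of degree $-1$, that we use, and put $G(x,y)=\delta_i(x,y)g(x-y)$. The kernel $G$ vanishes for $|x-y|<\bar r_{i+1}$. After extending $r_i$ and $r_{i+1}$ to $\frac1{100}$-Lipschitz functions on $\R^n$, its gradient is $O(|x-y|^{-2})$. Hence, for $x',x''\in S\cap B(x,r_{i+1}(x))$,
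\begin{equation}\label{lip}
|G(x',y)-G(x'',y)|\le\frac{C|x'-x''|}{(|x-y|+\bar r_{i+1}(x,y))^2}.
\end{equation}
In particular,
\begin{equation}\label{const}
\tm_l(x',y)\le C\,\tm_l(x,y)\qquad\text{for }x'\in S\cap B(x,r_{l+n}(x)).
\end{equation}

We measure smoothness at the scale $r_q$ by
\[
\LL_qg(x)=|g(x)|+r_q(x)\operatorname{Lip}\big(g|_{S\cap B(x,r_q(x))}\big),\qquad[W]_q=\sup_{\|f\|_2\le1}\|\LL_q(Wf)\|_2.
\]
Note that $\LL_{q+1}g\le\LL_qg$ and $\LL_q(gg')\le C\,\LL_qg\,\LL_qg'$.

Call a continuous kernel \emph{$p$-local} if it vanishes for $|x-y|>5r_p(x)$. For each $p$, choose a maximal family of balls $B=B(x_B,r_p(x_B))$, centered in $S$, such that the balls $B/4$ are disjoint. These \emph{$p$-balls} cover $S$. The balls $B^*=8B$ have overlap at most $C$, because $r_p$ varies by less than ten percent on each of them. If $W$ is $p$-local and $x\in S\cap B$, then $Wf=W(f1_{B^*})$ on $S\cap B(x,r_p(x))$.

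\begin{lemma}\label{piece}
There are antisymmetric $i$-local $\R^n$-valued kernels $X_i$ such that $(x-y)\cdot X_i=\delta_i$ and $[X_i]_{i+1}\le C$.
\end{lemma}

\begin{proof}
Let $j\equiv i\pmod n$. Take a smooth probability density $\varpi$ on the unit sphere, supported within distance $\eta$ of the $j$th coordinate vector. Put
\[
\kappa(z)=\mathrm{p.v.}\int\frac{\omega}{\omega\cdot z}\,\varpi(\omega)\,d\omega,\qquad\tilde c(z)=\frac1{|z|}\int_{S^{n-1}\cap z^\perp}\varpi.
\]
The function $\kappa$ is smooth, odd, and homogeneous of degree $-1$, and $z\cdot\kappa(z)=1$. Also $0\le\tilde c\le Cc_i$. Set $X_i=\delta_i\,\kappa(x-y)$.

For a real test function $F$, let $F_\omega$ be the density of the image of $F\,dz$ under $z\mapsto\omega\cdot z$. Then
\[
\int\|F_\omega\|_{L^2(\R)}^2\,\varpi(\omega)\,d\omega=\iint\tilde c(z-z')F(z)F(z')\,dz\,dz'=:\mathcal E(F).
\]
Boundedness of the Hilbert transform in each direction $\omega$ gives
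\begin{equation}\label{hilbert}
\Big|\iint\kappa(z-z')F(z)F'(z')\,dz\,dz'\Big|\le\pi\,\mathcal E(F)^{1/2}\mathcal E(F')^{1/2}.
\end{equation}

Let $\beta_x$ be a fixed smooth probability density rescaled to the ball $B(x,r_{i+1}(x))$. For $g=\kappa$ or $g=c_i$, put
\[
\bar g(x,y)=\iint g(z-z')\beta_x(z)\beta_y(z')\,dz\,dz'.
\]
If $B$ is an $i$-ball, then on $B^*\times B^*$,
\begin{equation}\label{smear}
|\bar g-\delta_i\,g(x-y)|\le C(\pp_i+\pp_{i+1}).
\end{equation}
Indeed, both terms are $O(1/\bar r_{i+1})$ for $|x-y|\le2\bar r_{i+1}$, and both are $O(1/\bar r_i)$ for $|x-y|\ge\bar r_i$. In between, $\delta_i=1$ and the difference is $O(\bar r_{i+1}|x-y|^{-2})$.

For real $f$ supported in $B^*$, put $F=\int f(x)\beta_x\,d\nu(x)$. By \eqref{smear}, $\mathcal E(F)\le C\langle\mm_i|f|,|f|\rangle\le C\|f\|_2^2$. Then \eqref{hilbert} bounds $\bar\kappa$ on $L^2(\nu|_{B^*})$, and \eqref{smear} bounds $X_i$ there. Summing over the $i$-balls gives $\|X_i\|\le C$. Finally, \eqref{lip} gives $\LL_{i+1}(X_if)\le|X_if|+C\pp_{i+1}|f|$.
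\end{proof}

Lemma \ref{piece} used the upper bound in Lemma \ref{stop}. The lower bound supplies averaging kernels that annihilate $x-y$.

\begin{lemma}\label{perp}
There are $l$-local kernels $T_l$, with values in the real $n\times n$ matrices, such that
\[
T_l(x,y)(x-y)=0,\qquad\int T_l(x,y)\,d\nu(y)=I_n,
\]
\[
\LL_{l+n}\big(T_l(\cdot,y)\big)(x)+\LL_{l+n}\big(T_l(x,\cdot)\big)(y)\le C\,\tm_l(x,y).
\]
\end{lemma}

\begin{proof}
Let $\Pi_z$ be the orthogonal projection onto $z^\perp$. Put
\[
T^0(x,y)=\sum_{i=l}^{l+n-1}\delta_i(x,y)c_i(x-y)\Pi_{x-y},\qquad H(x)=\int T^0(x,y)\,d\nu(y).
\]
A unit vector $v$ has a coordinate with $|v_j|\ge n^{-1/2}$. If $c_j(z)\ne0$, then
\[
|z\cdot v|/|z|\le2\eta+(1-1/n)^{1/2}\le1-1/(4n),
\]
so $\langle\Pi_zv,v\rangle\ge1/(4n)$. Every residue modulo $n$ occurs in the sum, so Lemma \ref{stop} gives $H(x)\ge I_n/(4n)$.

By \eqref{lip} and symmetry, $T^0$ satisfies the stated smoothness bound. By \eqref{lip} and \eqref{annuli}, $\LL_{l+n}H\le C$, and hence $\LL_{l+n}(H^{-1})\le C$. Take $T_l(x,y)=H(x)^{-1}T^0(x,y)$.
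\end{proof}

\subsection{Correction by perpendicular kernels}

\begin{lemma}\label{local}
Let $W$ be $p$-local.
\begin{enumerate}
\item If $q<p$, then $\|g\,W1-Wg\|_2\le C\gamma^{p-q}\|W\|\,\|\LL_qg\|_2$.
\item If $l+n<p\le q$ and $f\ge0$, then
\[
\big\||W1|\,\tm_lf\big\|_2\le C\|W\|\,\|f\|_2,\qquad\big\|\LL_q(W1)\,\tm_lf\big\|_2\le C[W]_q\|f\|_2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a $p$-ball. If $q<p$, then $B^*\subset B(x,r_q(x))$ for every $x\in S\cap B^*$. All suprema and infima below are taken within $S$.

(1) On $B$ we may replace $g$ by $g-g(x_B)$. Therefore
\[
\|g\,W1-Wg\|_{L^2(B)}\le C\|W\|\,\nu(B^*)^{1/2}\sup_{B^*}|g-g(x_B)|.
\]
The supremum is at most $C\gamma^{p-q}\inf_{B^*}\LL_qg$. Square and sum over $B$.

(2) By locality, $\int_B|W1|^2d\nu\le C\|W\|^2\nu(B^*)$ and $\int_B\LL_q(W1)^2d\nu\le[W]_q^2\,\nu(B^*)$. By \eqref{const}, $\sup_B\tm_lf\le C\inf_{B^*}\tm_lf$. Sum over $B$ and use $\|\tm_l\|\le C$.
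\end{proof}

\begin{lemma}\label{correct}
There is an integer $m$, depending only on $n$, with the following property. Let $W$ be an antisymmetric $p$-local $\R^n$-valued kernel, where $p\ge m$. Then there are antisymmetric $(p-m)$-local kernels $Z$ and $W'$ such that
\begin{enumerate}
\item $(x-y)\cdot W=(x-y)\cdot(Z+W')$ and $Z1=0$;
\item $\|W'\|\le\frac12\|W\|$ and $\|Z\|\le C\|W\|$;
\item $[Z]_q+[W']_q\le C[W]_q$ for $q\ge p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m>n+1$, $l=p-m+1$, $T=T_l$ and $b=W1$. Regarding $W$ and $b$ as row vectors, define
\[
U(x,y)=b(x)T(x,y),\qquad U'(x,y)=\int W(x,z)T(z,y)\,d\nu(z),\qquad V=U-U',
\]
\[
W'=\tfrac12(V^\top-V),\qquad Z=W-(U-U^\top)-W'.
\]
Both $U$ and $U'$ vanish for $|x-y|>6r_l(x)$. So all these kernels and their transposes are $(l-1)$-local. Clearly $Z$ and $W'$ are antisymmetric.

(1) Since $T(x,y)(x-y)=0$, both $U$ and $U^\top$ are perpendicular to $x-y$. This gives the first identity. Since $T1=I_n$, we have $U1=U'1=b$, so $V1=0$. Antisymmetry of $W$ gives
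\[
(U')^\top1(y)=-\int b(z)T(z,y)\,d\nu(z)=-U^\top1(y).
\]
Hence $W'1=\frac12V^\top1=U^\top1$, and $Z1=b-b+U^\top1-W'1=0$.

(2) Each entry of $Vf$ is a sum of $n$ terms $g\,W_j1-W_jg$, where $W_j$ is an entry of $W$ and $g$ is an entry of $Tf$. Since $\LL_{l+n}(Tf)\le C\tm_l|f|$, Lemma \ref{local}(1) gives
\[
\|W'\|\le\|V\|\le C\gamma^{m-n-1}\|W\|,
\]
with $C$ independent of $m$. Fix $m$ so that the coefficient is at most $\frac12$. Lemma \ref{local}(2) gives $\|U\|\le C\|W\|$, and hence $\|Z\|\le C\|W\|$.

(3) By Lemma \ref{perp} and antisymmetry of $W$,
\[
\LL_q(Uf)\le C\,\LL_q(b)\,\tm_l|f|,\qquad\LL_q(U^\top f)\le C\,\tm_l(|b||f|),
\]
\[
\LL_q((U')^\top f)\le C\,\tm_l|Wf|.
\]
The first two expressions are estimated in $L^2(\nu)$ by Lemma \ref{local}(2) and its adjoint form, and the third by $\|\tm_l\|\le C$. Also $[U']_q\le C[W]_q\|T\|\le C[W]_q$. These bounds prove (3).
\end{proof}

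\subsection{The trace class inequality}

Write $x_j$ also for multiplication by the $j$th coordinate.

\begin{theorem}\label{trace}
Let $n\ge1$, and let $\nu$ be any compactly supported measure on $\R^n$ satisfying \eqref{growth}. For every trace class operator $A$ on $L^2(\nu)$,
\[
|\langle A1,1\rangle|\le C\sum_j\|[x_j,A]\|_1.
\]
\end{theorem}

\begin{proof}
Adding a zero coordinate, we may assume $n\ge2$. Suppose first that \eqref{infinite} holds.

Start with $W_{i,0}=X_i$ and apply Lemma \ref{correct} successively $k_i=\lfloor i/m\rfloor$ times. For $k<k_i$, this replaces $W_{i,k}$ by $Z_{i,k}$ and $W_{i,k+1}$. We obtain
\[
\delta_i=(x-y)\cdot\Big(\sum_{k<k_i}Z_{i,k}+W_{i,k_i}\Big),\qquad\|W_{i,k_i}\|\le C2^{-k_i}.
\]
The kernel $Z_{i,k}$ is antisymmetric and $(i-(k+1)m)$-local, and
\[
Z_{i,k}1=0,\qquad\|Z_{i,k}\|\le C2^{-k},\qquad[Z_{i,k}]_{i+1}\le C^{k+1}.
\]

Fix $k$ and an entry of these vector kernels. Denote that entry of $Z_{i,k}$ by $Z_i$, so that $Z_i^*=-Z_i$. If $d>(k+1)m+1$, Lemma \ref{local}(1), with $W=Z_{i+d}$, $g=Z_if$ and $q=i+1$, gives
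\[
\|Z_{i+d}Z_i\|\le C^{k+1}\gamma^{d-(k+1)m-1}.
\]
After enlarging $C$, we therefore have for all $d\ge0$
\[
\|Z_iZ_{i+d}\|=\|Z_{i+d}Z_i\|\le\min\{C4^{-k},\,C^{k+1}\gamma^d\}.
\]
The square roots of these bounds have sum at most $C(k+1)2^{-k}$ over $d$. By the Cotlar--Stein lemma, all finite sums of the $Z_i$ obey a bound of this size. Summing over $k$, we see that
\[
Y^N=\sum_{i<N}\Big(\sum_{k<k_i}Z_{i,k}+W_{i,k_i}\Big)
\]
satisfies $\|Y^N\|\le C$. Moreover $(x-y)\cdot Y^N=1-\sigma_N$. Hence
\[
\Big|\iint A(x,y)(1-\sigma_N(x,y))\,d\nu\,d\nu\Big|=\Big|\sum_j\operatorname{Tr}\big([x_j,A]\,(Y_j^N)^\top\big)\Big|\le C\sum_j\|[x_j,A]\|_1.
\]
Since $\nu$ has no atoms, $\sigma_N\to0$ almost everywhere. This proves the inequality under \eqref{infinite}.

In general, by density it suffices to consider $A$ with a polynomial kernel. For a fixed polynomial kernel, both sides are continuous functions of finitely many moments of $\nu$. Indeed, the operator with kernel $\sum c_{\alpha\beta}x^\alpha y^\beta$ has trace norm $\|G^{1/2}cG^{1/2}\|_1$, where $G$ is the Gram matrix of the monomials.

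Let $\omega$ be the natural probability measure on the $n$th Cartesian power of the symmetric Cantor set in $[0,1]$ with ratio $2^{-n}$. It satisfies $\omega(B(x,t))\le Ct$. It also satisfies \eqref{infinite}. To see this, fix $x$ in its support, an index $j$, and a large $l_0$ depending only on $n$. Consider the points whose first $l+l_0$ digits in all coordinates agree with those of $x$, except for the $l$th digit of one fixed coordinate other than the $j$th. They form a set of measure $2^{-n(l+l_0)}$, at distance comparable to $2^{-nl}$ from $x$, on which $c_j(x-y)=1/|x-y|$. These sets are disjoint for different $l$, and each contributes at least a fixed positive amount to the integral.

Let $\omega_Q$ be the copy of $\omega$ in the closure of $Q$, and put $\nu_k=\sum_{Q\in\D_k}\nu(Q)\omega_Q$. These measures satisfy \eqref{infinite} and $\nu_k(B(x,t))\le Ct$, and their moments converge to those of $\nu$. Apply the first part to $\nu_k/C$ and let $k\to\infty$.
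\end{proof}

\section{Perturbations of Commuting Self-adjoint Tuples}

\subsection{Arbitrary norms in type I algebras}

For $A\in\BH$, write
\[
\|\nabla A\|_1=\sum_j\|[a_j,A]\|_1,\qquad\|\nabla A\|_\infty=\sum_j\|[a_j,A]\|,\qquad s_i(\nabla A)=\sum_js_i([a_j,A]),
\]
where $s_i$ is the $i$th singular value.

We use the following theorem of Moyart \cite{Moy}, the operator-valued form of a theorem of DeVore and Scherer. \emph{Let $f$ be a trigonometric polynomial on $\mathbb T^n$ with mean zero and finite rank coefficients, and let $N>0$. Then $f=f_1+f_\infty$, where both terms have mean zero and}
\begin{equation}\label{moyart}
\sum_j\|\partial_jf_1\|_1+N\sum_j\|\partial_jf_\infty\|_\infty\le C\sum_j\int_0^N\mu(\partial_jf).
\end{equation}
Here norms and singular values refer to $L_\infty(\mathbb T^n)\bar\otimes\BH$, with normalized Haar measure.

\begin{lemma}\label{Kclosed}
If $A$ has finite rank and $N\ge1$ is an integer, then $A=A'+A''$ with $A',A''$ of trace class and
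\[
\|\nabla A'\|_1+N\|\nabla A''\|_\infty\le C\sum_{i\le N}s_i(\nabla A).
\]
\end{lemma}

\begin{proof}
We may assume that the right side is positive. For $\delta>0$, put $b_j=\lfloor a_j/\delta\rfloor$ and $\beta_z(y)=e^{iz\cdot b}ye^{-iz\cdot b}$ for $z\in\mathbb T^n$. Let $A_0=\int\beta_z(A)dz$.

Apply \eqref{moyart} to $f(z)=\beta_z(A-A_0)$, noting that $\mu(\partial_jf)=\mu([b_j,A])$. For $r=1,\infty$, put $A_r=\int\beta_{-z}(f_r(z))dz$. Then $A=A_0+A_1+A_\infty$. Poincar\'e's inequality and integration by parts give
\[
\|A_r\|_r+\sum_j\|[b_j,A_r]\|_r\le C\sum_j\|\partial_jf_r\|_r.
\]
Since $\|a_j-\delta b_j\|\le\delta$, it follows that
\[
\|\nabla A_1\|_1+N\|\nabla A_\infty\|_\infty\le C\sum_{i\le N}s_i(\nabla A)+C\delta\|A\|_1.
\]
Also $\|\nabla A_0\|_1\le C\delta\|A\|_1$. Take $\delta$ small, $A'=A_0+A_1$ and $A''=A_\infty$.
\end{proof}

Now let $a$ be the tuple of coordinate multiplications on $L^2(\nu)$, where $\nu$ is a probability measure with compact support in $[0,\frac12)^n$. Put $\theta(Q)=\nu(Q)/\ell(Q)$, and let $N(t)$ be the number of cubes with $\theta(Q)>t$. For a bounded kernel $\lambda$, write $(A,\lambda)=\iint A(x,y)\lambda(x,y)\,d\nu\,d\nu$. The damping products in the next proof are of the kind used by Jones \cite{Jones} and by Bourgain and Brezis \cite{BB}.

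\begin{lemma}\label{split}
If $N(t)<\infty$, there is a bounded kernel $\lambda_t$ such that, for all trace class $A$,
\[
|(A,\lambda_t)|\le Ct\,\|\nabla A\|_1,\qquad|(A,1-\lambda_t)|\le CtN(t)\,\|\nabla A\|_\infty.
\]
\end{lemma}

\begin{proof}
Put $N=N(t)$, and call $Q$ \emph{heavy} if $\theta(Q)>t$. Apply Lemma \ref{basic}(1) to the projection onto the constants. It gives
\begin{equation}\label{heavy}
\sum_{Q\text{ heavy}}\theta(Q)=\Theta(N)\le\Theta(2^nN)-\Theta(N)\le2^ntN.
\end{equation}

Let $\chi_k$ be constant on each $R\in\D_k$, with value
\[
\chi_k(R)=(1-2^{-n})\max\{\exp(-d(Q,R)):Q\in\D_k\text{ heavy}\}.
\]
Here $d$ is the distance between the centers in units of $2^{-k}$, and an empty maximum is zero. The values of $\chi_k$ on adjacent cubes are comparable, and $\sum_k\sum_{R\in\D_k}\chi_k(R)\le CN$.

Put $g_k=\prod_{l>k}(1-\chi_l)$ for $k\ge-1$. Then $g_k=1$ for large $k$, and $\sum_k\chi_kg_k\le1$ by telescoping. Moreover,
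\[
\int_Rg_{l-1}\,d\nu\le t\,\ell(R)\qquad(R\in\D_l).
\]
This is clear if $R$ is not heavy. If $R$ is heavy, then $g_{l-1}=2^{-n}g_l$ on $R$, and the bound follows by downward induction from its $2^n$ children. Since $g_k\le2^ng_{l-1}$ for $l\ge k$, we conclude that
\begin{equation}\label{damped}
\int_Rg_k\,d\nu\le Ct\,\ell(R)\qquad(R\in\D_l,\ l\ge k).
\end{equation}
With $G_k(x,y)=g_k(x)g_k(y)$, define
\[
\lambda_t=G_0+\sum_{k\ge1}\phi_k(x-y)(G_k-G_{k-1}).
\]

\emph{The first estimate.} By \eqref{damped}, Theorem \ref{trace} applied to $g_0\nu$ bounds $(A,G_0)$ by $Ct\|\nabla A\|_1$.

The $k$th term of the sum is supported on the products $Q\times Q'$ with $Q\sim Q'$ in $\D_k$. On such a product, $G_k-G_{k-1}$ equals $G_k$ times a constant between $0$ and $C\chi_k(Q)^{1/2}\chi_k(Q')^{1/2}$. By \eqref{damped}, the measure $g_k1_{Q\cup Q'}\nu$ gives mass at most $Ctr$ to every ball of radius $r$. Apply Theorem \ref{trace} to this measure and the kernel $1_Q(x)\phi_k(x-y)A(x,y)1_{Q'}(y)$. Multiplication of kernels by $\phi_k(x-y)$ has norm at most $\|h_0\|_1$ on the trace class. So, with $u_Q=(\chi_kg_k)^{1/2}1_Q$, this block contributes at most
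\[
Ct\sum_j\|u_Q[a_j,A]u_{Q'}\|_1.
\]
Factor $[a_j,A]$ into two Hilbert--Schmidt operators, each of norm $\|[a_j,A]\|_1^{1/2}$. Since $\sum_k\sum_{Q\in\D_k}u_Q^2\le1$, the Cauchy--Schwarz inequality bounds the total by $Ct\|\nabla A\|_1$.

\emph{The second estimate.} Summation by parts and \eqref{LP} give
\[
1-\lambda_t=\sum_j(x_j-y_j)Y_j,\qquad Y_j=\sum_k2^k\psi_j(2^k(x-y))(1-G_k).
\]
It suffices to show that $\|Y_j\|_1\le CtN$. Write $1-G_k=(1-g_k(x))+g_k(x)(1-g_k(y))$. As $\psi_j$ is the Fourier transform of an integrable function,
\[
\|Y_j\|_1\le C\sum_k\ \sum_{Q\sim Q'\in\D_k}2^k\,\|(1-g_k)1_Q\|_2\,\nu(Q')^{1/2}.
\]
A term with $Q'$ heavy is at most $\theta(Q)+\theta(Q')$. By \eqref{heavy}, such terms total at most $CtN$.

In the other terms, $\nu(Q')\le t2^{-k}$. Also $1-g_k\le\sum_{l>k}\chi_l$. So they total at most
\[
Ct^{1/2}\sum_k2^{k/2}\sum_{l>k}\sum_{R\in\D_l}\chi_l(R)\,\nu(R)^{1/2}\le C\sum_l\sum_{R\in\D_l}\chi_l(R)\,(t\,\theta(R))^{1/2}.
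\]
Here $(t\theta(R))^{1/2}\le t$ unless $R$ is heavy, in which case it is at most $\theta(R)$. The last sum is therefore at most $CtN$.
\end{proof}

\begin{proposition}\label{typeI}
Let $\M$ be of type {\rm I}, and let $p$ be a finite rank abelian projection with $\theta_p$ bounded. For every finite rank $A\in\M$,
\[
|\tau(pA)|\le C\sum_j\int_0^\infty\theta_p\,\mu([a_j,A]).
\]
\end{proposition}

\begin{proof}
First let $\M=\BH$, so that we may take $p$ of rank one. Compressing to the cyclic subspace generated by its range, we may assume that $\mathcal H=L^2(\nu)$ and $\operatorname{Tr}(pA)=(A,1)$. Let $\theta_1\ge\theta_2\ge\cdots$ be the decreasing rearrangement of the numbers $\theta(Q)$, and put $t_m=2^{-m}\theta_1$. Since $N(t_0)=0$, we have $(A,1)=(A,\lambda_{t_0})$.

Suppose that $N(t_{m+1})<\infty$. By Lemma \ref{split}, the functional given by $\lambda_{t_m}-\lambda_{t_{m+1}}$ is bounded both by $Ct_m\|\nabla\cdot\|_1$ and by $Ct_mN(t_{m+1})\|\nabla\cdot\|_\infty$. Lemma \ref{Kclosed} gives
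\[
|(A,\lambda_{t_m}-\lambda_{t_{m+1}})|\le Ct_m\sum_{i\le N(t_{m+1})}s_i(\nabla A).
\]
Now $i\le N(t_{m+1})$ exactly when $t_m<2\theta_i$. Summing over $m$ therefore gives at most $C\sum_i\theta_is_i(\nabla A)$.

The remainder satisfies $|(A,\lambda_{t_m})|\le Ct_m\|\nabla A\|_1$. If all $N(t_m)$ are finite, it tends to zero. Otherwise stop at the first $m$ with $N(t_{m+1})=\infty$. Then $t_m\le2\theta_i$ for every $i$, and the remainder obeys the required bound.

In general, $\M$ is a countable direct sum of algebras $L_\infty(\Omega)\bar\otimes\mathcal B(\mathcal H)$, with $\mathcal H$ separable and $\tau=\int_\Omega\operatorname{Tr}$ for a $\sigma$-finite measure on $\Omega$. Almost every fiber of $p$ has rank at most one. Integrate the inequality just proved over the fibers, and apply the Hardy--Littlewood rearrangement inequality on $\Omega\times\mathbb N$.
\end{proof}

\subsection{The main theorem}

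\begin{theorem}\label{main}
Let $\M$ be a countably decomposable von Neumann algebra with a faithful normal semifinite trace, $E$ a fully symmetric space on $(0,\infty)$, and $a$ a commuting self-adjoint $n$-tuple in $\M$. Consider the following statements.
\begin{enumerate}
\item[(i)] For every $\epsilon>0$ there are commuting diagonal operators $d_1,\dots,d_n$ in $\M$ with $\max_j\{\|a_j-d_j\|,\|a_j-d_j\|_E\}\le\epsilon$.
\item[(ii)] $\theta_p\notin E^\times$ for every nonzero finite rank projection $p\in\M$.
\end{enumerate}
Then {\rm(ii)} implies {\rm(i)}. The converse holds if {\rm(a)} $E$ satisfies {\rm(QK)}, or {\rm(b)} $\M$ is of type {\rm I}, or {\rm(c)} $n=1$.
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{suff}. For the converse, suppose that $p\ne0$ and $\theta_p\in E^\times$. By Lemma \ref{basic}(2), we may assume that $\theta_p$ is bounded. In case (b) we may also assume that $p$ is abelian, by passing to a subprojection. Propositions \ref{QK}, \ref{typeI} and \ref{one} give, in the respective cases, a constant $c$ with
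\[
|\tau(pA)|\le c\sum_j\|[a_j,A]\|_E
\]
for all self-adjoint finite rank $A$.

Let $d$ be as in (i). Splitting its joint eigenprojections, we find finite rank projections $P_m\uparrow I$ that commute with $d$. Then $\|[a_j,P_m]\|_E\le2\epsilon$, and hence $\tau(p)\le2nc\epsilon$. This is impossible for small $\epsilon$.
\end{proof}

\subsection{Some consequences}

Taking $E=L_r$ gives the following.

\begin{corollary}
Let $1<r<\infty$ and $r'=r/(r-1)$. The tuple $a$ is an arbitrarily small $\max\{\|\cdot\|,\|\cdot\|_r\}$-perturbation of a commuting diagonal tuple if and only if
\[
\sum_Q\ell(Q)^{-r'}\,\tau\big((p\,e(Q)\,p)^{r'}\big)=\infty
\]
for every nonzero finite rank projection $p$. For $n=1$ and $r=1$, the corresponding condition is $\sup_Q\|p\,e(Q)\,p\|/\ell(Q)=\infty$.
\end{corollary}

\begin{remark}
By Lemma \ref{basic}(1), for $p\ne0$ there is $c>0$ with $\Theta_p(s)\ge cs^{1/n}$ for $s\ge1$. So $\theta_p\in E^\times$ forces $E\cap L_\infty\subset L_{n,1}$. Thus {\rm(ii)} is automatic in the ranges treated in \cite{LSS} and \cite{BSZZ2}, and Theorem \ref{main} contains those results for bounded tuples and fully symmetric norms.
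\end{remark}

\begin{corollary}\label{length}
For a commuting self-adjoint tuple $a$ in $\BH$, the following are equivalent.
\begin{enumerate}
\item There is a commuting diagonal tuple $d$ with every $a_j-d_j$ of trace class.
\item Such a tuple exists with $\max_j\|a_j-d_j\|_1$ arbitrarily small.
\item The spectral measure $e$ is concentrated on a Borel set of zero one-dimensional Hausdorff measure.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that (3) holds. If $\theta_p$ is bounded, then $p\,e(\cdot)\,p$ vanishes on every set of zero length, so $p=0$. Theorem \ref{suff} with $E=L_1$ gives (2), and (2) implies (1).

Suppose that (3) fails. Let $\xi$ be a unit separating vector for the von Neumann algebra generated by $a$, and put $\nu=\langle e(\cdot)\xi,\xi\rangle$. Let $\Omega_L$ be the union of the dyadic cubes with $\nu(Q)>L\ell(Q)$. The maximal such cubes have total side length at most $1/L$. Hence $\bigcap_L\Omega_L$ has zero length, and $\zeta=e(\R^n\setminus\Omega_L)\xi$ is nonzero for some $L$.

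The spectral measure of $\zeta$ has linear growth. Theorem \ref{trace}, applied on the cyclic subspace of $\zeta$, gives a constant $c$ with $|\langle A\zeta,\zeta\rangle|\le c\|\nabla A\|_1$ for all finite rank $A$. If (1) held, we could choose finite rank projections $P_m\uparrow I$ commuting with $d$. Then $\|[a_j,P_m]\|_1=\|[a_j-d_j,P_m]\|_1\to0$, which forces $\zeta=0$.
\end{proof}

\begin{remark}
There are compact plane sets of positive finite length all of whose orthogonal projections are null \cite[Chapter 9]{Mat}. Let $T$ be multiplication by $z$ on $L^2$ of length measure on such a set. Every real linear combination of $\operatorname{Re}T$ and $\operatorname{Im}T$ is diagonal modulo the trace class, but by Corollary \ref{length} the normal operator $T$ is not.
\end{remark}

\end{document}
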